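\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Mean versus almost everywhere convergence]{Mean versus almost everywhere convergence for series of dilated functions}
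\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{dilated functions, Davenport series, Carleson's theorem, Weyl multipliers, Riesz sequences, GCD matrices}

\begin{abstract}
We determine how much must be added to mean convergence to obtain almost everywhere convergence of $\sum c_kf(n_kx)$, where $(n_k)$ is increasing. For $f$ of bounded variation the Rademacher--Menshov factor $(\log k)^2$ can be replaced by $(\log\log\log k)^2$, and by nothing smaller. In particular, Carleson's theorem fails for Davenport series, even when the coefficients are nonnegative and the dilates are almost orthonormal. For Fourier coefficients $O(j^{-s})$, $1/2<s<1$, the factor is $(\log k)^{2-2s}(\log\log k)^{-2s}$. Its optimality uses the absence of zeros of the zeta function to the right of $s$.
\end{abstract}

\maketitle

\section{\bf Introduction and preliminary results}

We work on the circle $\T=\R/\Z$ and write $e(x)$ for $\exp(2\pi\ii x)$. For $1/2<s\le1$, let $\cC_s$ consist of the functions $f\sim\sum_{j\ne0}a_je(jx)$ with $a_j=O(|j|^{-s})$. Every function of bounded variation and mean zero lies in $\cC_1$. Our subject is the series
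\begin{equation}\label{series}
\sum_{k=1}^\infty c_kf(n_kx),\qquad f\in\cC_s,
\end{equation}
where $n_1<n_2<\cdots$ are positive integers. The model case is
$$\psi_s(x)=\sum_{j=1}^\infty\frac{\sin2\pi jx}{j^s}.$$
Since $\psi_1(x)=\pi(1/2-\{x\})$ on $(0,1)$, the choice $f=\psi_1$ gives the Davenport series.

Mean convergence of \eqref{series} is a matter of arithmetic. Put
$$G_s(m,n)=\frac{(m,n)^{2s}}{(mn)^s}.$$
The inner product of $\psi_s(mx)$ and $\psi_s(nx)$ is $\frac12\zeta(2s)G_s(m,n)$, and for any $f\in\cC_s$ the corresponding inner product is $O(G_s(m,n))$. We call $\{f(n_kx)\}$ a \emph{Bessel system} if \eqref{series} converges in $L^2$ for all $(c_k)\in\ell^2$, that is, if its Gram matrix is bounded on $\ell^2$. For $n_k=k$, Wintner \cite{Wi} characterized this property by the boundedness of the Dirichlet series formed with the Fourier coefficients of $f$.

For $f(x)=e(x)$, mean convergence implies almost everywhere convergence by Carleson's theorem \cite{C}. Gaposhkin \cite{G} showed that $(c_k)\in\ell^2$ still gives a.e.\ convergence when $\sum|a_j|<\infty$. Beyond this case, Br\'emont \cite{Br} and Berkes and Weber \cite{BW} estimate the Gram form and then apply the Rademacher--Menshov theorem. Their criteria therefore contain an arithmetic weight multiplied by $(\log k)^2$.

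Later work found nearly optimal conditions valid for all sequences $(n_k)$ at once. For $s=1$ the condition $\sum|c_k|^2(\log\log k)^\gamma<\infty$ suffices if $\gamma>2$ (Lewko and Radziwi\l\l\ \cite{LR}), and does not if $\gamma<2$ (Aistleitner, Berkes and Seip \cite{ABS}). For $s<1$, Aistleitner, Berkes, Seip and Weber \cite{ABSW} obtained the weight $\exp(K(\log k)^{1-s}(\log\log k)^{-s})$, which is sharp apart from the value of $K$. These weights reflect the worst possible GCD matrix, and to the stated precision they are the same for both kinds of convergence.

This leaves a basic question. Once the Gram form of a given series is under control, does a.e.\ convergence follow, as in Carleson's theorem? If not, what is the right substitute for $(\log k)^2$? For Bessel systems the results above provide the factor $(\log k)^2$, or $(\log\log k)^{2+\eps}$ when $s=1$. We know of no earlier example in $\cC_s$ showing that any factor is needed.

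We prove that a factor is needed and that its order is $L_s(k)^2$, where
\begin{equation}\label{L}
L_s(N)=\begin{cases}\log\log\log N,&s=1,\\ (\log N)^{1-s}(\log\log N)^{-s},&1/2<s<1.\end{cases}
\end{equation}
For small $N$ we take $L_s$ constant, so that it is nondecreasing and at least $1$. By \cite{Gal,ABS,LR}, $L_s(N)$ is of the order of the logarithm of the largest eigenvalue that an $N\times N$ matrix $(G_s(n_k,n_l))$ can have. Thus this eigenvalue takes over the role played by $N$ in the Rademacher--Menshov bound $\log N$.

\medskip
We record two known inequalities. For $u=(u_1,\dots,u_M)$ with $u_k\in L^2$, set
$$u^*=\max_{m\le M}\Big|\sum_{k\le m}u_k\Big|,\qquad V(u)^2=\sup_{\mathcal I}\sum_{I\in\mathcal I}\Big\|\sum_{k\in I}u_k\Big\|_2^2,$$
where $\mathcal I$ runs over families of disjoint intervals of indices. Splitting each initial segment into dyadic intervals gives the Rademacher--Menshov inequality
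\begin{equation}\label{RM}
\|u^*\|_2\le C\log(2M)\,V(u).
\end{equation}
For a sequence $v$ in a normed space, let
$$\Var_rv=\sup_{k_0<k_1<\cdots}\Big(\sum_i|v(k_{i+1})-v(k_i)|^r\Big)^{1/r}.$$
Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW} proved that the Fourier partial sums $S_kg$ of any $g\in L^2(\T)$ satisfy
\begin{equation}\label{VC}
\|\Var_r(S_kg)_k\|_2\le C_r\|g\|_2\qquad(r>2).
\end{equation}
This contains the Carleson--Hunt maximal inequality in $L^2$.

Unless stated otherwise, $C$ and $c$ denote positive constants depending at most on $s$ and on the parameter $\delta$ introduced below. The letter $p$ denotes a prime.

\section{\bf Main Results}

In all statements $1/2<s\le1$, and $(n_k)$ is an increasing sequence of positive integers.

\begin{theorem}\label{max}
Let $f\in\cC_s$. There is a constant $C_f$, depending only on $f$ and $s$, such that for all $n_1<\dots<n_N$ and all $c_1,\dots,c_N$, the functions $u_k(x)=c_kf(n_kx)$ satisfy
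$$\|u^*\|_2\le C_f\,L_s(N)\,V(u).$$
\end{theorem}

\begin{theorem}\label{conv}
Let $f\in\cC_s$. If $\sum_kc_kL_s(k)f(n_kx)$ converges unconditionally in $L^2$, then $\sum_kc_kf(n_kx)$ converges a.e. This is the case, in particular, if
\begin{equation}\label{gcd}
\sum_{k,l}|c_kc_l|\,L_s(k)L_s(l)\,\frac{(n_k,n_l)^{2s}}{(n_kn_l)^s}<\infty.
\end{equation}
\end{theorem}

For arbitrary functions in place of $f(n_kx)$, the first assertion holds with $\log k$ in place of $L_s(k)$; see \cite{Be}.

To state the converse we introduce the condition
\begin{equation}\tag{$H_s$}
\zeta(z)\ne0\quad\text{for }\Re z>s.
\end{equation}
It holds trivially for $s=1$. For $s<1$ it follows from the Riemann hypothesis, whose recent formal proof by Alp\"oge, with Claude, is described in \cite{Ba}. For $s\ge7/8$ it also follows from \cite{OA}. We have not examined those proofs, and we keep $(H_s)$ as an explicit assumption. It enters only in Lemma \ref{config}(b).

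\begin{theorem}\label{div}
Assume $(H_s)$. Let $\delta>0$, and let $w\ge1$ be nondecreasing with
$$\liminf_{k\to\infty}\frac{w(k)}{L_s(k)^2}=0.$$
Then there are an increasing sequence $(n_k)$ and numbers $c_k\ge0$ such that
\begin{equation}\label{dom}
\sup_k\sum_{l\ne k}G_s(n_k,n_l)\le\delta,\qquad\sum_kc_k^2w(k)<\infty,
\end{equation}
and $\sum_kc_k\psi_s(n_kx)$ diverges a.e. If $s=1$, we can also have $\sum_kc_k^2w(n_k)<\infty$.

If $s<1$ and $(H_s)$ is not assumed, the statement holds with $\log\log k$ in place of $L_s(k)$.
\end{theorem}

The first inequality in \eqref{dom} puts the Gram matrix of the normalized dilates within $\delta$ of the identity in operator norm. For $\delta<1$ it is the sufficient condition for a Riesz sequence given in \cite[Section 3]{BW}. Taking $w=1$, we see without any hypothesis that for each $s\in(1/2,1]$ there is a Riesz sequence $\{\psi_s(n_kx)\}$ for which Carleson's theorem fails.

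\begin{corollary}\label{weyl}
Assume $(H_s)$, and let $w\ge1$ be nondecreasing. The following are equivalent.
\begin{itemize}
\item[(i)] For every Bessel system $\{f(n_kx)\}$ with $f\in\cC_s$, the condition $\sum|c_k|^2w(k)<\infty$ implies the a.e.\ convergence of \eqref{series}.
\item[(ii)] $\inf_kw(k)/L_s(k)^2>0$.
\end{itemize}
The implication from {\rm(ii)} to {\rm(i)} does not require $(H_s)$.
\end{corollary}

Indeed, an expansion in a Bessel system with square summable coefficients converges unconditionally in $L^2$, so Theorems \ref{conv} and \ref{div} give the two implications. Filling in the missing frequencies with zero coefficients gives the following.

\begin{corollary}\label{dav}
Let $w\ge1$ be nondecreasing with $w(n)=o((\log\log\log n)^2)$. There are $b_n\ge0$ such that $\sum_nb_nw(n)^{1/2}(\{nx\}-\frac12)$ converges unconditionally in $L^2$, while $\sum_nb_n(\{nx\}-\frac12)$ diverges a.e. No such $b_n$ exist for $w(n)=L_1(n)^2$.
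\end{corollary}

\begin{remark}
Theorem \ref{conv} turns any estimate for the GCD form into a pointwise criterion. The eigenvalue bound of \cite{LR}, applied on the blocks $2^r\le\log\log k<2^{r+1}$, recovers the condition $\gamma>2$ quoted above. The weighted estimate in \cite[Section 1]{BW} shows that $(\log k)^2$ can be replaced by $L_s(k)^2$ in Br\'emont's criterion as formulated there. If $f$ has bounded variation and mean zero and satisfies Wintner's condition, then $\sum c_kf(kx)$ converges a.e.\ whenever $\sum|c_k|^2L_1(k)^2<\infty$.
\end{remark}

The idea behind Theorem \ref{div} is that the harmonics of $\psi_s$ can carry many sets of integers, lying in successive ranges, onto one common set. The order of the frequencies is then lost, and a rearranged Fourier series can be hidden inside \eqref{series}. Theorem \ref{max} shows that only about $\exp(CL_s(N))$ ranges can be mixed in this way.

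Section \ref{aux} contains two lemmas for the upper bound and two for the lower bound. The three theorems are proved in Sections \ref{pmax}--\ref{pdiv}.

\section{\bf Auxiliary Results}\label{aux}

\subsection{A multi-frequency inequality}
The first lemma is a form of Bourgain's chaining argument \cite{Bo}; compare \cite[Lemma 3.1]{NOT}.

\begin{lemma}\label{multi}
Let $r>2$, $\Delta>0$, and $\lambda_m=\lambda_0+m\Delta$ for $0\le m<R$. For each $m$, let $F_m(0)=0,F_m(1),\dots,F_m(N)$ be trigonometric polynomials with spectra in $[\lambda_m,\lambda_m+7\Delta]$. Then
$$\Big\|\max_k\Big|\sum_mF_m(k)\Big|\Big\|_2\le C_rR^{1/2-1/r}\Big(\sum_m\|\Var_rF_m\|_2^2\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
First let $v(0)=0,v(1),\dots,v(N)$ be vectors in Euclidean $\mathbb C^R$, and put $B=\Var_rv$. We claim that
\begin{equation}\label{chain}
\Big(\Delta\int_0^{1/\Delta}\max_k\Big|\sum_mv_m(k)e(\lambda_mt)\Big|^2dt\Big)^{1/2}\le C_rR^{1/2-1/r}B.
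\end{equation}
A $2^{-j}B$-separated subset of $\{v(k)\}$ has at most $2^{jr}+1$ points. Take a maximal one for each $j\ge1$, take $\{0\}$ for $j=0$, and link each point to a nearest point of the preceding set. Then every $v(k)$ is a sum of increments, of which the $j$th belongs to a fixed set of at most $2^{jr}+1$ vectors of length at most $2^{1-j}B$. The exponential sum with coefficient vector $z$ has quadratic mean $|z|$ on $[0,1/\Delta]$ and supremum at most $\sqrt R\,|z|$. So the left side of \eqref{chain} is at most $C\sum_j2^{-j}B\min(2^{jr/2},\sqrt R)$, which proves the claim.

Let $F_m^{(i)}(k)$ be obtained from $F_m(k)$ by the Fourier multiplier $((\xi-\lambda_m)/7\Delta)^i$. On the relevant spectrum, the multiplier $(\xi-\lambda_m)/7\Delta$ is given by convolution with a kernel whose $L^1$ norm is an absolute constant $C_0$. Hence $\|\Var_rF_m^{(i)}\|_2\le C_0^i\|\Var_rF_m\|_2$. By Taylor's formula,
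$$F_m(k)(x+t)=e(\lambda_mt)\sum_{i\ge0}\frac{(14\pi\ii\Delta t)^i}{i!}F_m^{(i)}(k)(x).$$
The norm to be estimated is unchanged if we replace $x$ by $x+t$ and take the quadratic mean over $t\in[0,1/\Delta]$. For fixed $x$ and $i$, apply \eqref{chain} to $v_m(k)=F_m^{(i)}(k)(x)$. Since $r\ge2$, we have $(\Var_rv)^2\le\sum_m(\Var_rv_m)^2$. Integrating in $x$ and summing over $i$ completes the proof.
\end{proof}

\subsection{High harmonics}
Let $|a_j|\le j^{-s}$ for $j\ge1$. For a set $\cJ$ of positive integers, write
$$T_{\cJ}h(x)=\sum_{j\in\cJ}a_jh(jx).$$
We use the random Euler product and the splitting by the largest prime factor from \cite{LR}. Part (ii) exploits the additional information that the spectrum is narrow.

\begin{lemma}\label{tail}
Let $N$ be large and $L=L_s(N)$. There are $J>y\ge2$, with $\log\log J\le CL$, and with $\log y\le CL$ if $s<1$, such that the following holds for every trigonometric polynomial $h$ with at most $N$ frequencies, all positive.
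\begin{itemize}
\item[(i)] $\|T_{(J,\infty)}h\|_2\le2\|h\|_2/\log N$.
\item[(ii)] If $s<1$ and the ratio of any two frequencies of $h$ is at most $\exp(y^{-4}/4)$, then $\|T_{(y,J]}h\|_2\le2\|h\|_2/\log N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X(p)$ be independent and uniform on the unit circle, and extend $X$ completely multiplicatively. The law of $\zeta_t=\sum_jX(j)j^{-s-\ii t}$ does not depend on $t$. By \cite[Section 4]{LR}, for large $q$,
$$(\E|\zeta_t|^q)^{1/q}\le\begin{cases}C\log q,&s=1,\\ \exp(Cq^{1/s-1}/\log q),&s<1.\end{cases}$$
Assume $\|h\|_2=1$ and set $\E_hY=\E\big(Y\,|\sum_n|\hat h(n)|X(n)|^2\big)$. This is an expectation with respect to a probability density bounded by $N$. Hence $\E_hY\le(N\E Y^q)^{1/q}$ for $Y\ge0$ and $q\ge1$. Taking $q=(\log N)/L$ gives
\begin{equation}\label{z4}
\E_h|\zeta_t|^4\le e^{CL}.
\end{equation}
If $b_j\ge0$ for all $j$, and $b_j\ge j^{-s}$ for $j\in\cJ$, then
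\begin{equation}\label{maj}
\|T_{\cJ}h\|_2^2\le\sum_{jn=j'n'}b_jb_{j'}|\hat h(n)\hat h(n')|=\E_h\Big|\sum_jb_jX(j)\Big|^2.
\end{equation}

Put $y=(e^L\log N)^A$, where $A=A(s)$ is large, and let $\Pi=\sum_{p>y}X(p)p^{-s}$. Khintchine's inequality and the choice $q=\log N$ give $\E_h|\Pi|^4\le C(\log N)^2y^{2-4s}$. Suppose that every $j\in\cJ$ has a prime factor exceeding $y$. Then \eqref{maj} applies with the coefficients of $\Pi\zeta_0$. By \eqref{z4} and the Cauchy--Schwarz inequality,
\begin{equation}\label{rough}
\|T_{\cJ}h\|_2^2\le Ce^{CL}y^{1-2s}\log N\le(\log N)^{-2}.
\end{equation}

For (i) it remains to show that the sum of $j^{-s}$ over the $y$-smooth $j>J$ is at most $1/\log N$. For $0<\eta<s$ this sum is at most $J^{-\eta}\prod_{p\le y}(1-p^{\eta-s})^{-1}$. If $s=1$, take $\eta=1/\log y$ and $\log J=2(\log y)^2$; the bound is then $y^{-2}(\log y)^C$. If $s<1$, take $\eta=1/4$ and $\log J=12y$; the bound is then at most $e^{-y}$. In both cases $y$ and $J$ have the required size.

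For (ii), by \eqref{rough} we need only treat the set $\cJ$ of $y$-smooth integers in $(y,J]$. Each of them has a divisor in $(y,y^2]$. So \eqref{maj} applies with the coefficients of $D_0\zeta_0$, where
$$D_t=\sum_{y<m\le y^2}X(m)m^{-s-\ii t}.$$
Let $\eps=y^{-4}/4$, and let $\mu$ be the probability measure with $\int e^{\ii tu}d\mu(t)=(1-|u|/2\eps)_+$. Every nonzero term of \eqref{maj} has $|\log(j/j')|=|\log(n'/n)|\le\eps$. Therefore
$$\|T_{\cJ}h\|_2^2\le2\int\E_h|D_t\zeta_t|^2d\mu(t)\le e^{CL}\Big(\E_h\int|D_t|^4d\mu(t)\Big)^{1/2}.$$
The logarithms of distinct integers up to $y^4$ differ by at least $2\eps$. Hence, for every $X$,
$$\int|D_t|^4d\mu(t)\le\sum_{m>y^2}d(m)^2m^{-2s}\le Cy^{1-2s},$$
where $d(m)$ is the divisor function. For large $A$ we obtain $\|T_{\cJ}h\|_2\le1/\log N$.
\end{proof}

\subsection{Polynomials with disjoint spectra}
Karagulyan \cite{K} used Demeter's example for directional Hilbert transforms \cite{D} to show that rearranged trigonometric sums attain the bound \eqref{RM} in $L^2$ norm. For divergence we need the logarithmic gain on a single level set. We start from an analogue of that example over $\F_3$ and equalize its level sets by means of Gauss sums.

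\begin{lemma}\label{men}
Let $\ell$ be a large integer, $M=9^\ell$, and $0<\eta\le1/M$. Put $\Sigma=\eta^{-1}\exp(C\ell^2\log\ell)$, with $C$ a suitable absolute constant. There are trigonometric polynomials $\gamma_1,\dots,\gamma_M$ with disjoint spectra, and a set $E\subset\T$, such that
$$\sum_i\|\gamma_i\|_2^2\le\eta,\qquad|E|=\frac\eta{120},\qquad\gamma^*\ge\frac\ell{30}\quad\text{on }E.$$
Together they have at most $\Sigma$ frequencies, each of modulus at most $\Sigma^{C\ell^2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: ordering by slopes.}
For $z\in\F_3((1/t))$, let $z_k$ be the coefficient of $t^{-k}$, and put $\chi(z)=\omega^{z_1}$, where $\omega=e(1/3)$. Let $\mathbb P$ be the compact group of series $\sum_{k\ge1}z_kt^{-k}$. Give it the Haar probability measure and the lexicographic order, with $0<1<2$.

Consider the pairs $a,b\in\F_3[t]$ with $a$ monic and $\deg b<\deg a<\ell$, allowing $b=0$. There are at most $M$ of them. Order them by the value of $b/a\in\mathbb P$, breaking ties arbitrarily, and put
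$$\varphi_{a,b}(x,y)=3^{-\deg a}\chi(ax+by),\qquad x,y\in\mathbb P.$$
These are multiples of distinct characters. They depend only on the first $\ell$ digits of $x$ and $y$, and $\sum\|\varphi_{a,b}\|_2^2=\ell$. For every $\tau\in\mathbb P$, the sum $S_\tau=\sum_{b/a<\tau}\varphi_{a,b}$ is a partial sum in our order.

For $0\le h<\ell/2$, let $Y_h=\{y:y_1=\dots=y_h=0,\ y_{h+1}=1\}$. We claim that for $y\in Y_h$,
\begin{equation}\label{im}
\Im S_\tau(-\tau y,y)=-\frac{\sqrt3}2\,3^h\,\#\{1\le k<\ell-h:\tau_k=1\}.
\end{equation}
Fix $a$ of degree $m$. At $x=-\tau y$ we have $\chi(ax+by)=\chi(ay(b/a-\tau))$, and $ay$ has leading term $t^{m-h-1}$. Group the $b$ with $b/a<\tau$ by the first position $k$ at which $b/a$ and $\tau$ differ.
\begin{itemize}
\item If $k>m-h$, the character equals $1$.
\item If $k<m-h$, the group is invariant under $b\mapsto b+t^h$, which multiplies the character by $\omega$. Its sum is therefore $0$.
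\item If $k=m-h$, each digit $d<\tau_k$ occurs as $(b/a)_k$ for exactly $3^h$ values of $b$, and the character then equals $\omega^{d-\tau_k}$. The sum is $0$, $3^h\omega^{-1}$ or $-3^h$, according as $\tau_k$ is $0$, $1$ or $2$.
\end{itemize}
Summing over the $3^m$ polynomials $a$, with weight $3^{-m}$, and then over $m$ gives \eqref{im}.

For at least half of all $\tau$, the count in \eqref{im} is at least $\ell/8$. As $\tau$ varies, $-\tau y$ is uniformly distributed in a subgroup of measure $3^{-h-1}$, and $|Y_h|=3^{-h-1}$. Hence
\begin{equation}\label{levels}
\big|\{(x,y):y\in Y_h,\ \varphi^*(x,y)\ge3^h\ell/10\}\big|\ge9^{-h}/18.
\end{equation}

\emph{Step 2: equalizing the levels.}
Let $q_h=9^{\ell-h}$. Choose a nontrivial additive character $\chi_h$ of $\F_{q_h}$ and an additive injection $\pi_h:\F_3^{h+1}\to\F_{q_h}$. For $z^{(h)}\in\F_{q_h}$, set
$$\rho_h(y,z^{(h)})=q_h^{-1/2}\sum_{\alpha\in\F_{q_h}}\chi_h\big(\pi_h(y_1,\dots,y_h,y_{h+1}-1)\alpha^2+\alpha z^{(h)}\big).$$
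If $y\notin Y_h$, this is a normalized quadratic Gauss sum, so $|\rho_h|=1$. If $y\in Y_h$, it equals $3^{\ell-h}\mathbf 1_{\{z^{(h)}=0\}}$. In both cases $\rho_h(y,\cdot)$ has $L^2$ norm $1$.

Let $v=\lceil\ell9^{-\ell}/\eta\rceil\le1/\eta$. Introduce one more variable $z'\in\Z/v\Z$, and define
$$\Gamma_{a,b}=3^{-\ell}\varphi_{a,b}(x,y)\,\mathbf 1_{\{z'=0\}}\prod_{0\le h<\ell/2}\rho_h(y,z^{(h)}).$$
These are functions on a product of $D\le2\ell^2$ cyclic groups, one of order $v$ and the others of order $3$.

Their spectra are disjoint. Indeed, for fixed $\alpha$ the summand in $\rho_h$ is a constant multiple of a character of $(y,z^{(h)})$. So the $z^{(h)}$-components of a character occurring in $\Gamma_{a,b}$ determine all the $\alpha$'s, and its $(x,y)$-component then determines $(a,b)$.

We have $\sum\|\Gamma_{a,b}\|_2^2=\ell9^{-\ell}/v\in[\eta/2,\eta]$. The sets $Y_h$ are disjoint, so \eqref{levels} shows that $\Gamma^*\ge\ell/10$ on a set of measure at least
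$$\sum_{0\le h<\ell/2}\frac{9^{-h}}{18}\cdot\frac{9^{h-\ell}}v\ge\frac\eta{72}.$$

\emph{Step 3: passage to the circle.}
Lift the $\Gamma_{a,b}$ to step functions on $\T^D$, using the map $\theta\mapsto\lfloor q\theta\rfloor$ for a cyclic factor of order $q$. The $k$th character of $\Z/q\Z$ lifts to a function with spectrum in $k+q\Z$, whose coefficient at $\xi\ne0$ has modulus at most $q/(\pi|\xi|)$. Thus distinct characters lift to functions with disjoint spectra. Moreover, discarding the frequencies with $|\xi|>Rq$ in some coordinate removes at most a fraction $D/R$ of the squared norm.

The discarded parts are mutually orthogonal. By \eqref{RM}, their maximal function has squared norm at most $C\ell^2\eta D/R$. Take $R$ to be a large constant multiple of $D$. Then this maximal function exceeds $\ell/20$ on a set of measure at most $\eta/200$. So the truncated polynomials have maximal function at least $\ell/20$ on a set of measure at least $\eta/120$. They have at most $v(9R)^D\le\Sigma$ frequencies.

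Finally let $B=\lceil\Sigma^4\rceil$, and restrict the polynomials to the curve $(\theta,B\theta,\dots,B^{D-1}\theta)$, $\theta\in\T$. Distinct frequencies remain distinct and have modulus at most $B^D$. The curve spends time exactly $B^{-D}$ in each cube of the grid of side $1/B$. On such a cube every partial sum varies by at most $2\pi D\Sigma^2/B\le1$. Hence the maximal function of the restrictions is at least $\ell/30$ on a set of measure at least $\eta/120$. Adding zero polynomials to reach $M$ terms and shrinking the set completes the proof.
\end{proof}

\subsection{Sets with a common image}
Fix $0<\delta\le1$.

\begin{definition}
An $(\ell,\kappa)$-\emph{configuration} consists of nonempty finite sets of positive integers $\cD_1,\dots,\cD_M,\cE$, with $M=9^\ell\le|\cE|$, such that $\max\cD_i<\min\cD_{i+1}$ and
\begin{gather}
\sum_{d'\in\cD_i,\ d'\ne d}G_s(d,d')\le\delta\qquad(d\in\cD_i),\label{A2}\\
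\beta_i:=\sum_{d\in\cD_i}\ \sum_{j:\,dj\in\cE}j^{-s}\ge\kappa\sqrt{|\cD_i|\,|\cE|}.\label{A3}
\end{gather}
\end{definition}

We cut these sets out of the divisor sets familiar from G\'al's theorem \cite{Gal}.

\begin{lemma}\label{config}
There is $\kappa=\kappa(s,\delta)>0$ such that, for every large integer $P$, an $(\ell,\kappa)$-configuration exists with the following properties.
\begin{itemize}
\item[(a)] If $s=1$, its elements are $P$-smooth and at most $\exp(P^4)$, and $\ell=\lfloor\frac14\log\log P\rfloor$.
\item[(b)] If $s<1$, its elements divide $\prod_{P<p\le2P}p$. One can take $\ell=\lfloor cP^{1-s}/\log P\rfloor$ under $(H_s)$, and $\ell=\lfloor c\log P\rfloor$ without it.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with a selection principle. Suppose a nonempty set $\cA$ is cut into $R$ consecutive pieces $\cA_i$, possibly empty, each satisfying \eqref{A2}. Suppose also that
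\begin{equation}\label{sel}
\sum_{j:\,dj\in\cE}j^{-s}\ge\tau\quad(d\in\cA),\qquad\tau^2|\cA|\ge\kappa_0R|\cE|.
\end{equation}
The squared $\ell^2$ norm of the Dirichlet convolution of $\mathbf 1_{\cA_i}$ with $j^{-s}$ is
$$\zeta(2s)\sum_{d,d'\in\cA_i}G_s(d,d')\le2\zeta(2s)|\cA_i|.$$
Pairing this convolution with $\mathbf 1_{\cE}$ gives $\tau^2|\cA_i|\le2\zeta(2s)|\cE|$. The pieces with $\tau^2|\cA_i|<\kappa_0|\cE|/2$ contain at most half of $\cA$. So at least $\kappa_0R/(4\zeta(2s))$ pieces satisfy the opposite inequality, and hence satisfy \eqref{A3} with $\kappa=\sqrt{\kappa_0/2}$. Since $|\cE|\ge\tau$, we obtain a configuration whenever
\begin{equation}\label{size}
9^\ell\le\min\big(\tau,\ \kappa_0R/(4\zeta(2s))\big).
\end{equation}

(a) Let $\cB$ and $\cB'$ be the sets of $P$-smooth integers all of whose exponents are less than $P^2$ and $P^2+P$, respectively. Then $|\cB'|\le(1+1/P)^P|\cB|\le3|\cB|$. By the pigeonhole principle there is an $m$ for which
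$$\cA=\cB\cap[P^m,P^{m+1}),\qquad\cE=\cB'\cap[P^m,P^{m+2})$$
satisfy $|\cA|\ge|\cE|/6>0$. If $d\in\cA$ and $j\le P$, then $dj\in\cE$. So we may take $\tau=\log P$.

Cut $\cA$ by $R=\lceil(\log P)/\eps\rceil$ intervals of logarithmic length $\eps$, where $\eps$ is small. If $d\ne d'$ lie in one piece and $d'/d=b/a$ in lowest terms, then $a$ is $P$-smooth and $0<|b-a|\le2\eps a$. By Mertens' theorem, the sum in \eqref{A2} is at most
$$\sum_{a\ P\text{-smooth}}\frac1a\cdot4\eps a\cdot\frac2a\le C\eps\log P.$$
Choose $\eps=\delta/(C\log P)$. Then \eqref{A2} holds, $R\asymp\log^2P$, and \eqref{sel} holds with a constant $\kappa_0>0$. The stated $\ell$ satisfies \eqref{size}.

(b) Now $p$ runs over $(P,2P]$, and $\cB$ is the set of divisors of $\prod p$. Put
$$\lambda=\sum_pp^{-s}\asymp\frac{P^{1-s}}{\log P},\qquad Z=\prod_p(1+p^{-s}),\qquad\sigma^2=\sum_pp^{-s}\log^2p.$$
Let $Y=\sum_p\eta_p\log p$, where the $\eta_p\in\{-1,0,1\}$ are independent and take each of the values $\pm1$ with probability $1/(2p^s+2)$. We first show that
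\begin{equation}\label{conc}
\Pr(|Y|\le\eps)\le C_1\eps/\sigma
\end{equation}
for $\eps=1$, and under $(H_s)$ also for $\eps=e^{-c\lambda}$.

The characteristic function of $Y$ is positive and at most $e^{-\Theta(t)/2}$, where
$$\Theta(t)=\sum_pp^{-s}(1-\cos(t\log p)).$$
By Esseen's concentration inequality it suffices to bound the integral of $e^{-\Theta/2}$ over $|t|\le1/\eps$ by $C/\sigma$. For $|t|\le1/\log2P$ we have $\Theta(t)\ge t^2\sigma^2/3$, which gives such a contribution.

For larger $t$, fix a smooth $W\ge0$ supported in $(1,2)$ with integral $1$, and write
$$\sum_pW(p/P)p^{\ii t}\log p=P^{1+\ii t}\int W(u)u^{\ii t}du+\mathcal R(t).$$
The prime number theorem gives $\mathcal R(t)=O(P/\log^3P)$ for $|t|\le1$. Under $(H_s)$, the explicit formula gives $\mathcal R(t)=O(P^s\log(2+|t|))$ for all $t$. This is because the Mellin transform of $W$ decays rapidly and there are $O(\log(2+|t|))$ zeros per unit of height near $t$. In particular $\mathcal R(t)=o(P)$ for $|t|\le e^\lambda$. Since $|\int W(u)u^{\ii t}du|\le1-c\min(1,t^2)$, comparison with $t=0$ gives
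$$\Theta(t)\ge c_0\lambda\min(1,t^2),$$
with $0<c_0\le1$. This holds for $1/\log2P\le|t|\le1$, and under $(H_s)$ also for $1\le|t|\le e^\lambda$. Thus \eqref{conc} holds with $\eps=1$, and under $(H_s)$ with $\eps=e^{-c_0\lambda/4}$.

Choose $d$ uniformly in $\cB$. The mean of
$$r(d)=\sum_{d'\in\cB,\ |\log(d'/d)|\le\eps}G_s(d,d')$$
equals $Z\Pr(|Y|\le\eps)$. So $r(d)\le H:=4C_1Z\eps/\sigma$ with probability at least $3/4$. Note that $H\ge1$, since $r(d)\ge1$.

Next, the integers $j$ with $dj\in\cB$, weighted by $j^{-s}$, have total mass $Z_d=\prod_{p\nmid d}(1+p^{-s})$. Under the normalized weights, $\log j$ has mean $\mu_d=\sum_{p\nmid d}\log p/(p^s+1)$ and variance at most $\sigma^2$. As functions of $d$, the quantities $\log Z_d$ and $\mu_d$ have means $\frac12\log Z$ and $\mu:=\mu_1/2$. Their variances are $o(1)$, because $s>1/2$. By Chebyshev's inequality, at least half of all $d\in\cB$ satisfy both
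$$r(d)\le H\qquad\text{and}\qquad\sum_{j:\,dj\in\cB,\ |\log j-\mu|\le3\sigma}j^{-s}\ge\tau:=\sqrt Z/4.$$
Call such $d$ good. By the pigeonhole principle there is an integer $m$ for which
\begin{align*}
\cA'&=\{d\text{ good}:m\sigma\le\log d<(m+1)\sigma\},\\
\cE&=\{b\in\cB:(m-3)\sigma\le\log b-\mu<(m+4)\sigma\}
\end{align*}
satisfy $|\cA'|\ge|\cE|/14>0$.

Cut $\cA'$ by $R=\lceil\sigma/\eps\rceil$ intervals of logarithmic length $\eps$. Retain each element independently with probability $\delta/2H$. Then delete every retained element whose sum \eqref{A2}, taken over the retained elements of its piece, exceeds $\delta$. By Markov's inequality, a retained element survives with probability at least $1/2$. So some outcome $\cA$ has $|\cA|\ge\delta|\cA'|/4H$, and
$$\frac{\tau^2|\cA|}{R|\cE|}\ge\frac Z{16}\cdot\frac{\delta}{56H}\cdot\frac\eps{2\sigma}\ge c.$$
This is \eqref{sel}. Since $\log\tau\asymp\lambda$ and $R\ge\sigma/\eps$, both stated values of $\ell$ satisfy \eqref{size}.
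\end{proof}

\section{\bf Proof of Theorem \ref{max}}\label{pmax}

By \eqref{RM} we may assume that $N$ is large, and we may assume $f\ne0$. Put $L=L_s(N)$ and $g=\sum_kc_ke(n_kx)$. Let $g_I$ be the part of $g$ with frequencies in $I\subset\R$.

Taking singletons in the definition of $V$ gives $\|f\|_2\|g\|_2\le V(u)$. Passing to the positive or the negative part of the spectrum of $f$ does not increase $V(u)$. After conjugating and normalizing, it therefore suffices to prove
$$\|u^*\|_2\le CL\,(V(u)+\|g\|_2)$$
when $f=\sum_{j\ge1}a_je(jx)$ and $|a_j|\le j^{-s}$.

Take $y$ and $J$ from Lemma \ref{tail}. By part (i) and \eqref{RM}, the harmonics $j>J$ contribute at most $C\|g\|_2$ to $\|u^*\|_2$. Let $T=T_{[1,J]}$. Part (i) also shows that for disjoint intervals $I$,
\begin{equation}\label{V'}
\Big(\sum_I\|Tg_I\|_2^2\Big)^{1/2}\le V':=V(u)+2\|g\|_2.
\end{equation}
It remains to estimate $\sup_t|Tg_{(0,t]}|$.

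\medskip
\emph{Narrow windows.} Fix $r>2$ with $1/r>1-s$, and put
$$(\eps,Y)=\begin{cases}((\log J)^{-r},\ J),&s=1,\\ (y^{-4}/4,\ y),&s<1.\end{cases}$$
In both cases $\log(1/\eps)\le CL$. We claim that for every window $W=[X,Xe^\eps)$,
\begin{equation}\label{win}
\Big\|\sup_t|Tg_{W\cap(0,t]}|\Big\|_2\le C\|g_W\|_2.
\end{equation}
If $s<1$, the harmonics in $(Y,J]$ obey this bound by Lemma \ref{tail}(ii) and \eqref{RM}. So in both cases we need only consider $j\le Y$.

Let $H\le Y$ be a power of $2$, and put $b=\lceil\eps H\rceil$. Cut $[H,2H)\cap[1,Y]$ into $R\le2H/b$ groups $\cJ_m\subset[H+mb,H+(m+1)b)$. The spectrum of $T_{\cJ_m}g_{W\cap(0,t]}$ lies in an interval with left endpoint $(H+mb)X$ and length at most
$$bXe^\eps+2HX(e^\eps-1)\le7bX.$$
By \eqref{VC} and the triangle inequality over $j\in\cJ_m$, the $r$-variation in $t$ of this polynomial has $L^2$ norm at most $CbH^{-s}\|g_W\|_2$. Lemma \ref{multi}, with $\Delta=bX$, bounds the contribution of $[H,2H)$ to \eqref{win} by
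$$CR^{1-1/r}bH^{-s}\|g_W\|_2\le C\big(\eps^{1/r}H^{1-s}+H^{1-s-1/r}\big)\|g_W\|_2.$$
By the choice of $r$ and $\eps$, the sum of these bounds over $H$ is at most $C\|g_W\|_2$. This proves \eqref{win}.

\medskip
\emph{Assembling the windows.} Partition $[1,\infty)$ into consecutive windows. Group them into consecutive blocks $B_0,B_1,\dots$ of $M=\lceil(\log J)/\eps\rceil$ windows each. Then $\log(2M)\le CL$. Every $Tg_{(0,t]}$ is the sum of three parts, which we estimate in turn.

The first part is a sum over complete blocks. The spectrum of $Tg_{B_i}$ lies in $B_i\cup B_{i+1}$. So the sums over even $i\le i_0$ are Fourier partial sums of a single function, and so are the sums over odd $i\le i_0$. By the Carleson--Hunt inequality and \eqref{V'}, this part has maximal function of norm at most $CV'$.

The second part is a sum over complete windows within one block. Apply \eqref{RM} to the $M$ windows of each block, and bound the maximum over blocks by the square function. By \eqref{V'}, the resulting norm is at most $C\log(2M)V'$.

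The third part is an initial piece of one window. Summing the squares of \eqref{win} over all windows bounds its maximal function in norm by $C\|g\|_2$. The theorem follows. \qed

\section{\bf Proof of Theorem \ref{conv}}

Let $B_r=\{k:2^r\le L_s(k)<2^{r+1}\}$ for $r\ge0$. These are finite intervals. Let $u^{(r)}$ be the sequence $(c_kf(n_kx))_{k\in B_r}$. By unconditional convergence there is $U<\infty$ such that
$$\Big\|\sum_k\theta_kc_kL_s(k)f(n_kx)\Big\|_2\le U$$
for all finitely supported $(\theta_k)$ with $|\theta_k|\le1$.

Choose disjoint intervals inside finitely many of the $B_r$. On an interval in $B_r$ take $\theta_k=\pm2^r/L_s(k)$, with one independent random sign for each interval, and take $\theta_k=0$ elsewhere. Averaging over the signs gives
$$\sum_r4^rV(u^{(r)})^2\le U^2.$$
In particular $\sum_r\|\sum_{k\in B_r}c_kf(n_kx)\|_2<\infty$, so the series of block sums converges a.e. By Theorem \ref{max}, we also have $\sum_r\|(u^{(r)})^*\|_2^2\le4C_f^2U^2$. Hence $(u^{(r)})^*\to0$ a.e., and the full series converges a.e.

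Finally, the inner products of the dilates are $O(G_s(n_k,n_l))$, so \eqref{gcd} implies the required unconditional convergence. \qed

\section{\bf Proof of Theorem \ref{div}}\label{pdiv}

We may assume $\delta\le1$. Write $L=L_s$ if $(H_s)$ is assumed, and $L(N)=\log\log N$ otherwise. We first construct finite examples. Under $(H_s)$ they also show that Theorem \ref{max} is sharp for every large $N$.

\begin{proposition}\label{block}
For every large $N$ there are a set $\cN$ of at most $N$ positive integers and numbers $c_n\ge0$, $n\in\cN$, such that
$$\max_{n\in\cN}\sum_{n'\in\cN,\ n'\ne n}G_s(n,n')\le2\delta,\qquad\sum_{n\in\cN}c_n^2\le1,$$
and
$$\Big|\Big\{x:\max_t\Big|\sum_{n\in\cN,\ n\le t}c_n\psi_s(nx)\Big|\ge cL(N)\Big\}\Big|\ge c.$$
If $s=1$, we can take $\cN\subset[1,N]$.
\end{proposition}

\begin{proof}
Take a configuration from Lemma \ref{config}, with $P$ large. Let $\rho\in(0,1]$ be a small constant, to be chosen below. Apply Lemma \ref{men} with $\eta=\rho/|\cE|$, and denote its polynomials and its set by $\gamma_i^0$ and $E^0$. Let $F\ge1$ bound the moduli of their frequencies. Put
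$$d_+=\max\cD_M,\qquad K=\Sigma\sum_i|\cD_i|,\qquad\Xi=4\lceil F+1\rceil d_+.$$
Let $Q$ be the least integer exceeding $(K/\delta)^2$ that is divisible by every prime occurring in the configuration. Define
$$\gamma_i(x)=e((1+Q\Xi)x)\,\gamma_i^0(Qx+\theta),\qquad E=\{x:Qx+\theta\in E^0\},$$
where $\theta\in\T$ is chosen as follows.

Let $\nu(x)=\sum_{b\in\cE}\mathbf 1_E(bx)$ count the dilates of $E$ that cover $x$. (Towers of such dilates also underlie Marstrand's counterexample \cite{M}.) For $b\ne b'$, the pair $(Qbx+\theta,Qb'x+\theta)$ is uniform on $\T^2$ when $(x,\theta)$ is. So we can fix $\theta$ with
\begin{equation}\label{nu}
\int\nu\le\rho,\qquad\int(\nu-1)_+^2\le\int\nu(\nu-1)\le\rho^2.
\end{equation}

\emph{Frequencies and coefficients.}
The spectra $\Lambda_i$ of the $\gamma_i$ are disjoint and consist of positive integers congruent to $1$ modulo $Q$. By the choice of $\Xi$, the ratio of any two of these integers is less than $1+1/d_+$. Let
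$$\cN=\{d\xi:\ d\in\cD_i,\ \xi\in\Lambda_i,\ 1\le i\le M\}.$$
These products are distinct, there are at most $K$ of them, and those with index $i$ precede those with index $i+1$.

We have $G_s(d\xi,d'\xi')=G_s(d,d')G_s(\xi,\xi')$. If $\xi\ne\xi'$, then the numerator and denominator of the reduced fraction $\xi/\xi'$ are distinct and congruent modulo $Q$. Hence $G_s(\xi,\xi')\le Q^{-s}$. Together with \eqref{A2}, this bounds the off-diagonal row sums on $\cN$ by $\delta+KQ^{-s}\le2\delta$.

For the moment we allow complex coefficients. Put $c_{d\xi}=|\cE|\hat\gamma_i(\xi)/\beta_i$ for $d\in\cD_i$ and $\xi\in\Lambda_i$. By \eqref{A3},
$$\sum_n|c_n|^2=\sum_i\frac{|\cE|^2|\cD_i|}{\beta_i^2}\|\gamma_i\|_2^2\le\frac\rho{\kappa^2}.$$
Let $\Phi_i(x)=\sum_{d\in\cD_i}\sum_{\xi\in\Lambda_i}c_{d\xi}\psi_s(d\xi x)$. The bound on the row sums and \eqref{RM} give
\begin{equation}\label{up}
\|\Phi^*\|_2\le C_2\ell\sqrt\rho,
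\end{equation}
with $C_2$ independent of $\rho$.

\medskip
\emph{The lower bound.}
For $x\in E$, let $m(x)$ be the first index at which the maximum $\gamma^*(x)$ is attained. Let $\omega(x)=\sum_{i\le m(x)}\gamma_i(x)/\gamma^*(x)$, and put
$$w_i=\omega\,\mathbf 1_{E\cap\{m\ge i\}}.$$
Each $w_i$ is $e(x)$ times a function of period $1/Q$, so its spectrum lies in $1+Q\Z$. Also $\|w_i\|_2^2\le\eta$, and
$$\sum_i\langle\gamma_i,w_i\rangle=\int_E\gamma^*\ge\frac{\eta\ell}{3600}.$$
Since $|\sum_i\Phi_i(x)\overline{w_i(bx)}|\le\Phi^*(x)\mathbf 1_E(bx)$, we have
\begin{equation}\label{test}
\int\Phi^*\nu\ge\Big|\sum_i\sum_{b\in\cE}\int\Phi_i(x)\overline{w_i(bx)}\,dx\Big|.
\end{equation}

Expand $2\ii\psi_s(x)=\sum_{j\ne0}\operatorname{sgn}(j)|j|^{-s}e(jx)$. A nonzero term on the right of \eqref{test} requires $dj\xi=b\xi'$ with $\xi'\equiv1\pmod Q$. Now $d$ and $b$ are composed of primes dividing $Q$, whereas $\xi$ and $\xi'$ are coprime to $Q$. So this equation means that $d\mid b$, $j=(b/d)j'$ and $\xi'=j'\xi$, where $j'\equiv1\pmod Q$. Summing $(b/d)^{-s}$ over $d\in\cD_i$ and $b\in\cE$ with $d\mid b$ produces $\beta_i$. Thus the right side of \eqref{test} equals
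$$\frac{|\cE|}2\Big|\sum_i\sum_{j'\equiv1\,(Q)}\frac{\operatorname{sgn}j'}{|j'|^s}\sum_{\xi\in\Lambda_i}\hat\gamma_i(\xi)\overline{\hat w_i(j'\xi)}\Big|.$$
The terms with $j'=1$ add up to $\int_E\gamma^*$. By the Cauchy--Schwarz inequality in $j'$, the others total at most
$$CQ^{-s}\sqrt\eta\sum_i\sum_\xi|\hat\gamma_i(\xi)|\le CQ^{-s}\eta\sqrt\Sigma\le C\eta.$$
Hence, for large $\ell$, we have $\int\Phi^*\nu\ge c_1\rho\ell$ with $c_1=10^{-4}$.

Now fix $\rho$ so small that $C_2\sqrt\rho\le c_1/2$. By \eqref{nu} and \eqref{up},
$$\int_{\{\nu\ge1\}}\Phi^*\ge c_1\rho\ell-C_2\ell\rho^{3/2}\ge\frac{c_1\rho\ell}2.$$
The set $\{\nu\ge1\}$ has measure at most $\rho$. So $A=\{\Phi^*\ge c_1\ell/4\}$ satisfies
$$c_1\rho\ell/4\le\int_A\Phi^*\le C_2\ell\sqrt\rho\,|A|^{1/2},$$
and therefore $|A|\ge c$.

Split the coefficients into the positive and negative parts of their real and imaginary parts. One of these four nonnegative sequences has maximal partial sum at least $c_1\ell/16$ on a set of measure at least $|A|/4$. Multiplying it by $\kappa$ makes its $\ell^2$ norm at most $1$.

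\medskip
\emph{The choice of $P$.}
If $s=1$, then $\Sigma$, $F$, $\Xi$, $K$, $Q$ and $\max\cN$ are all at most $\exp(P^C)$. We take $P=\lfloor(\log N)^{1/C}\rfloor$. Then $\cN\subset[1,N]$ and $\ell\asymp\log\log\log N$.

If $s<1$, then $|\cE|$ and $\sum_i|\cD_i|$ are at most $\exp(CP/\log P)$. Also $\ell^2\log\ell\le P/\log P$, because $s>1/2$. Hence $K\le\exp(CP/\log P)$. We take $P=\lfloor c\log N\log\log N\rfloor$. Then $K\le N$ and $\ell\asymp L(N)$.
\end{proof}

We now finish the proof of the theorem. Choose a rapidly increasing sequence $N_r$, $r\ge1$, with $w(N_r)\le2^{-r}L(N_r)^2$. Apply Proposition \ref{block} with $N=\lfloor N_r^{1/4}\rfloor$, and note that $L(N)\asymp L(N_r)$. Multiply the resulting frequencies by $m_r=\lfloor N_r^{3/4}\rfloor$, and divide the coefficients by $L(N_r)$. This gives the $r$th block of our series.

Let $F_{r-1}$ be the largest frequency in the earlier blocks, with $F_0=1$. Since $3s/4>1/4$, we can take $N_r$ so large that
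$$m_r>F_{r-1},\qquad F_{r-1}+N_r^{1/4}\le N_r,\qquad(F_{r-1}+N_r^{1/4})\Big(\frac{F_{r-1}}{m_r}\Big)^s\le\delta2^{-r}.$$
The blocks then form an increasing sequence $(n_k)$. The function $G_s$ is invariant under a common dilation, and $G_s(n,n')\le(n/n')^s$ for $n<n'$. So all off-diagonal row sums are at most $3\delta$. Starting with $\delta/3$ gives the first part of \eqref{dom}.

The indices in the $r$th block are at most $N_r$, so
$$\sum_kc_k^2w(k)\le\sum_r\frac{w(N_r)}{L(N_r)^2}\le1.$$
If $s=1$, the frequencies in the $r$th block are also at most $N_r$, and the same bound holds for $\sum_kc_k^2w(n_k)$.

Finally, there is a constant $c>0$, and there are sets $A_r$ of period $1/m_r$ and measure at least $c$, such that at each point of $A_r$ some sum of consecutive terms of the $r$th block has modulus at least $c$. For every interval $I$ we have $|I\cap A_r|\ge c(|I|-2/m_r)$. Hence $|I\cap\limsup_rA_r|\ge c|I|$. By the Lebesgue density theorem, $\limsup_rA_r$ has full measure, and the series diverges at each of its points. \qed

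\end{document}
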